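\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ccpt}{C^\infty_{\mathrm{cpt}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Conjugate linear perturbations and stable Yang--Mills connections]{Conjugate linear perturbations and stable Yang--Mills connections in four dimensions}
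\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weakly stable Yang--Mills connection on $\R^4$ with compact, simple structure group is self-dual or anti-self-dual. Nothing is assumed about the growth or decay of the curvature. In particular, the stability theorem of Bourguignon, Lawson, and Simons on the four-sphere holds for every compact, simple group. The curvature term of the Hessian resembles a conjugate linear perturbation of Jackiw--Rossi type.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In \cite{BLS79,BL81}, Bourguignon, Lawson, and Simons proved that a weakly stable Yang--Mills connection on the round four-sphere, with structure group $\SU(2)$ or $\SU(3)$, is self-dual or anti-self-dual. Stability cannot be omitted; cf. \cite{SSU89}. Their argument shows that the components of $F^+$ commute with those of $F^-$, and then uses that the group is small. For the same two groups, Taubes bounded the Morse index of the other critical points from below \cite{T83}. For arbitrary compact groups, Stern proved that a local minimizer on a compact, homogeneous four-manifold splits into a self-dual and an anti-self-dual part, which commute \cite{S10}.

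To our knowledge, it has remained open whether the original theorem holds for all simple groups. The basic test case is the direct sum of an $\SU(2)$ instanton and an $\SU(2)$ anti-instanton, regarded as an $\SU(4)$ connection. It satisfies the conclusion of Stern's theorem, and if the two charges cancel, then the index theorem supplies no variations to test it with.

\smallskip

In this paper, we settle this problem, and at the same time we remove the hypothesis that the action is finite. Our main result, Theorem~\ref{theorem:main}, states that every weakly stable Yang--Mills connection on $\R^4$ with compact, simple structure group satisfies
\[
	F^+ \equiv 0 \qquad \text{or} \qquad F^- \equiv 0.
\]
For a general compact group, the same holds in each simple factor. The curvature may grow arbitrarily fast. This is in contrast with related classification theorems, such as Micallef's for minimal surfaces in $\R^4$ \cite{M84} and Badran's for the abelian Higgs model on $\R^4$ \cite{B26}, which assume parabolicity and quadratic energy growth, respectively.

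\smallskip

A similar structure appears in Nagy's generalized Jackiw--Rossi theory \cite{N21}; cf. \cite{JR81,M15}. There, the bilinear pairing of spinors turns a bilinear form on a twisting bundle into a conjugate linear perturbation of a Dirac operator, and the perturbation acts as a mass wherever it is nondegenerate. The Hessian of the Yang--Mills functional can be written in two ways,
\[
	Q(a) = \int \left( |\im D^\pm a|^2 + \langle \cA^\pm a, a \rangle \right),
\]
where $D^\pm$ are the two chiral Dirac operators and $\cA^\pm$ is a sum of three such conjugate linear maps, built from $F^\pm$. Stability again turns the conjugate linear term into a mass: it forces $\|D^- b\|_{L^2}$ to control $[F^-, b]$ on compact sets.

By duality, this lower bound yields an approximate Green's function for $D^+$, with a pole at any given point $p$, that is square integrable at infinity. We multiply it by a twistor spinor that vanishes at $p$. The pole then becomes a gauge transformation, the growth at infinity is harmless, and we get variations on which $Q$ is almost zero. It follows that $\ad (F^+) \circ \ad (F^-)$ vanishes at $p$. This is stronger than the vanishing of the commutator, and it is enough for all simple groups.

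Several ingredients are classical. Pairing harmonic spinors with twistor spinors to get variations goes back to \cite{BCL77}, and averaging the Hessian over such variations is the method of \cite{T83}. Passing from an a priori estimate to solvability is as in \cite{H65}, and the Cauchy--Schwarz inequality for a nonnegative Hessian is used in a similar way in \cite{B26}. The new step is the use of Green's functions in place of harmonic spinors, which makes the argument independent of any index theorem.

\smallskip

We end with applications to the four-sphere, to three dimensions, and to the curvature of stable connections on closed manifolds.

\subsection*{Organization of the paper:} In Section~\ref{sec:hessian}, we identify the conjugate linear part of the Hessian and prove the lower bound for the Dirac operator. Section~\ref{sec:local} contains the local theory of the pole. In Section~\ref{sec:main}, we prove the main theorem, and Section~\ref{sec:applications} contains the applications. The algebraic facts that we need are collected in Appendix~\ref{app:algebra}.

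\bigskip

\section{The Hessian and its conjugate linear part}
\label{sec:hessian}

Let $G$ be a compact, connected Lie group, and fix an invariant inner product on its Lie algebra, $\g$. Then $\g$ is the orthogonal sum of its center and its simple ideals. Let $A$ be a smooth connection on a principal $G$-bundle over a Riemannian manifold, and let $F$ be its curvature. For a simple ideal $\s$, we write $F_\s$ for the corresponding component of $F$.

If $a$ is a compactly supported 1-form with values in the adjoint bundle, then the curvature of $A + \epsilon a$ is $F + \epsilon \, \rd_A a + \tfrac{1}{2} \epsilon^2 [a \wedge a]$. Hence the coefficient of $\epsilon^2$ in the change of the action, $\int |F|^2$, is
\begin{equation}
	Q(a) = \int \left( |\rd_A a|^2 + \langle F, [a \wedge a] \rangle \right). \label{eq:Q}
\end{equation}
This is finite even if the action is not.

\begin{definition}
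	The connection $A$ is a \emph{weakly stable Yang--Mills connection} if $\rd_A^* F = 0$ and $Q(a) \geqslant 0$ for all smooth, compactly supported $a$.
\end{definition}

We write $L^q_k$ for the Sobolev space of sections with $k$ derivatives in $L^q$. By density, weak stability implies that $Q(a) \geqslant 0$ for all compactly supported $a \in L^2_1$.

Until Section~\ref{sec:applications}, the manifold is $\R^4$ and the bundle is trivialized. We identify $\R^4$ with the quaternions, $\HH$, via $x = \sum_\mu x_\mu e_\mu$, where $e_0 = 1$ and $e_1 e_2 = e_3$. Greek indices run from 0 to 3, and $i, j, k$ run from 1 to 3. A $\g$-valued 1-form, $\sum_\mu a_\mu \rd x_\mu$, is identified with the function $\sum_\mu e_\mu a_\mu$, which takes values in
\[
	\cE = \HH \otimes_\R \g.
\]
Left and right multiplication by quaternions, conjugation, $\re$, and $\im$ act on the first factor of $\cE$. The Lie bracket with an element of $\g$ acts on the second. For a 2-form $\Omega$, let $\Omega_1^\pm = \Omega_{01} \pm \Omega_{23}$, and define $\Omega_2^\pm$ and $\Omega_3^\pm$ by permuting $1,2,3$ cyclically. These are the components of the self-dual and anti-self-dual parts, $\Omega^\pm$.

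With $\nabla_\nu = \partial_\nu + \ad (A_\nu)$, we define two pairs of operators:
\begin{enumerate}
	\item The chiral Dirac operators are
	\[
		D^+ a = \sum_\nu (\nabla_\nu a) \, \overline{e}_\nu, \qquad D^- a = \sum_\nu \overline{e}_\nu \, \nabla_\nu a.
	\]
	\item The perturbation terms are
	\[
		\cA^+ a = \sum_i e_i \, [F_i^+, a], \qquad \cA^- a = \sum_i [F_i^-, a] \, e_i.
	\]
\end{enumerate}
The operator $D^+$ commutes with left multiplication by constant quaternions, and $D^-$ commutes with right multiplication. Both are elliptic. If $\psi$ or $b$ has compact support, then integration by parts gives
\begin{equation}
	\int \langle D^+ \psi, \overline{b} \rangle = - \int \langle \psi, \overline{D^- b} \rangle. \label{eq:adjoint}
\end{equation}
The maps $\cA^\pm$ are symmetric, since each summand is a product of two commuting, skew-symmetric maps.

\begin{example}
	Left multiplication by $e_1$ is a complex structure on $\cE$. It makes $\cE$ a half-spinor module twisted by $\g \otimes \mathbb{C}$, and it makes $D^+$ complex linear. Left multiplication by $e_2$ is then the conjugate linear map induced by the bilinear pairing of spinors and the inner product of $\g$. Thus
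	\[
		e_2 \ad (F_2^+) + e_3 \ad (F_3^+) = \left( \ad (F_2^+) + e_1 \ad (F_3^+) \right) e_2
	\]
	is a conjugate linear perturbation of the kind denoted by $\cA_\Phi$ in \cite[Section~1]{N21}. Here $\Phi$ is a skew-symmetric bilinear form on $\g \otimes \mathbb{C}$, given by the curvature. The remaining summand of $\cA^+$ is conjugate linear for the complex structure $e_2$.
\end{example}

The next lemma shows that these maps perturb the squares of the Dirac operators into the Hessian.

\begin{lemma}
\label{lemma:weitzenbock}
	Let $q^\pm (a) = |\im D^\pm a|^2 + \langle \cA^\pm a, a \rangle$. Then, for all compactly supported $a \in L^2_1$,
	\[
		Q(a) = \int q^+ (a) = \int q^- (a).
	\]
\end{lemma}

\begin{proof}
	By Lemma~\ref{lemma:components}, $q^\pm (a) = 2 |(\rd_A a)^\pm|^2 + 2 \langle F^\pm, [a \wedge a] \rangle$. Thus, the average of $q^+ (a)$ and $q^- (a)$ is the integrand in \eqref{eq:Q}. For smooth $a$, half of their difference, as a 4-form, is
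	\[
		\langle \rd_A a \wedge \rd_A a \rangle + \langle F \wedge [a \wedge a] \rangle = \rd \langle a \wedge \rd_A a \rangle,
	\]
	which integrates to zero. The general case follows by density.
\end{proof}

The quadratic form of a conjugate linear map changes sign when its argument is multiplied by the complex structure, while $|D^\pm a|$ does not change. Summing over the three complex structures gives the following identities. They continue to hold after multiplication by the twistor spinor $x$, which reflects the conformal equivariance of the Dirac operator.

\begin{lemma}
\label{lemma:average}
	Let $u (x) = 1$ or $u (x) = x$. For $\cE$-valued functions $\psi$ and $b$ that are locally in $L^2_1$, we have, almost everywhere,
	\begin{align}
		\im D^+ (u e_\alpha \psi) &= \im \left( u e_\alpha D^+ \psi \right), \label{eq:twistor} \\
		\sum_\alpha q^+ (u e_\alpha \psi) &= 3 |u|^2 |D^+ \psi|^2, \label{eq:trace_plus} \\
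		\sum_\alpha \overline{e}_\alpha \, \overline{u} \, \overline{e}_j \, \cA^+ (u e_\alpha \psi) &= 4 |u|^2 [F_j^+, \psi], \label{eq:recover_plus}
	\end{align}
	and
	\begin{equation}
		\sum_\alpha q^- (b e_\alpha) = 3 |D^- b|^2, \qquad \sum_\alpha \cA^- (b e_\alpha) \, \overline{e}_k \, \overline{e}_\alpha = 4 [F_k^-, b]. \label{eq:minus}
	\end{equation}
\end{lemma}

\begin{proof}
	Equation \eqref{eq:twistor} is clear for $u = 1$. For $u = x$, identity \eqref{eq:quaternion_sum} gives
	\[
		D^+ (x e_\alpha \psi) - x e_\alpha D^+ \psi = \sum_\nu e_\nu (e_\alpha \psi) \overline{e}_\nu = 4 \re (e_\alpha \psi),
	\]
	which has no imaginary part.

	For $v \in \cE$, the elements $\re (u e_\alpha v) = \re (e_\alpha v u)$ are, up to sign, the four components of $v u$. Hence
	\[
		\sum_\alpha |\im (u e_\alpha v)|^2 = 4 |u|^2 |v|^2 - |u|^2 |v|^2 = 3 |u|^2 |v|^2.
	\]
	Using \eqref{eq:quaternion_sum} again,
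	\[
		\sum_\alpha \langle \cA^+ (u e_\alpha \psi), u e_\alpha \psi \rangle = \sum_i 4 \re (\overline{u} e_i u) \, \langle [F_i^+, \psi], \psi \rangle = 0.
	\]
	These two formulas and \eqref{eq:twistor} prove \eqref{eq:trace_plus}. The left-hand side of \eqref{eq:recover_plus} equals
	\[
		\sum_i 4 \re (\overline{u} \, \overline{e}_j e_i u) \, [F_i^+, \psi] = 4 |u|^2 [F_j^+, \psi].
	\]
	The proof of \eqref{eq:minus} is the same, with $u = 1$ and with the quaternions acting from the right.
\end{proof}

Let $B_r$ be the open ball of radius $r$ around the origin, and let $B = B_1$. We can now show that, for a stable connection, the conjugate linear term acts as a mass.

\begin{theorem}
\label{theorem:gap}
	Let $A$ be a weakly stable Yang--Mills connection on $\R^4$. There is a constant $C$, such that for all $t \in \Ccpt (B; \cE)$ and all compactly supported $a, b \in L^2_1 (\R^4; \cE)$,
	\begin{align}
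		\left| \int \langle \cA^\pm a, t \rangle \right| &\leqslant C \left( Q(a)^{1/2} + \| \im D^\pm a \|_{L^2 (\supp t)} \right) \| t \|_{L^2_1}, \label{ineq:CS} \\
		\left| \int \langle [F_k^-, b], t \rangle \right| &\leqslant C \, \| D^- b \|_{L^2 (\R^4)} \, \| t \|_{L^2_1}. \label{ineq:gap}
	\end{align}
\end{theorem}

\begin{proof}
	By Lemma~\ref{lemma:weitzenbock}, the symmetric bilinear form of $Q$ is
	\[
		Q(a, t) = \int \left( \langle \im D^\pm a, \im D^\pm t \rangle + \langle \cA^\pm a, t \rangle \right).
	\]
	Since $Q$ is nonnegative, $|Q(a,t)| \leqslant Q(a)^{1/2} Q(t)^{1/2}$. Both $Q(t)^{1/2}$ and $\| D^\pm t \|_{L^2}$ are at most $C \| t \|_{L^2_1}$, because $A$ and $F$ are bounded on $B$. This proves \eqref{ineq:CS}.

	The four numbers $Q(b e_\alpha)$ are nonnegative, and by \eqref{eq:minus} their sum is $3 \| D^- b \|_{L^2}^2$. Also, $|\im D^- (b e_\alpha)| \leqslant |D^- b|$. Apply \eqref{ineq:CS} to $a = b e_\alpha$ and the test function $t e_\alpha e_k$, and sum over $\alpha$. The second identity in \eqref{eq:minus} then gives \eqref{ineq:gap}.
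\end{proof}

\bigskip

\section{The local theory}
\label{sec:local}

\subsection{The model case}

Let $D_0^\pm$ be the Dirac operators of the product connection, and let
\[
	K(x) = \frac{x}{2 \pi^2 |x|^4}, \qquad \theta_\alpha (x) = - \frac{\re (e_\alpha x)}{2 \pi^2 |x|^2}.
\]
The following lemma says that $K$ is a fundamental solution, and that multiplication by the twistor spinor turns it into an exact 1-form.

\begin{lemma}
\label{lemma:model}
	We have $D_0^\pm K = \delta_0$, the Dirac measure at the origin. Away from the origin, $x e_\alpha K = \rd \theta_\alpha$.
\end{lemma}

\begin{proof}
	The function $\Gamma = - (4 \pi^2 |x|^2)^{-1}$ satisfies $\sum_\nu \partial_\nu^2 \Gamma = \delta_0$, and $K = \sum_\mu e_\mu \partial_\mu \Gamma$. This gives the first claim. For $c \in \HH$, identity \eqref{eq:reflection} shows that the gradient of $\langle x, c \rangle |x|^{-2}$ is
	\[
		\frac{|x|^2 c - 2 \langle x, c \rangle x}{|x|^4} = - \frac{x \overline{c} x}{|x|^4}.
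	\]
	The second claim is the case $c = \overline{e}_\alpha$.
\end{proof}

\subsection{Fundamental solutions on a small ball}

Fix a point of $\R^4$, and translate it to the origin. Choose a gauge in which $A(0) = 0$, so that $|A(x)| \leqslant C |x|$ on $B$. Pulling $A$ back by a dilation preserves weak stability, and it can make $\sup_B |A|$ as small as we wish. We say that $A$ is \emph{normalized} if $A(0) = 0$ and $\sup_B |A|$ is small enough for the next lemma. We also fix a function $\chi \in \Ccpt (B; [0,1])$ that is equal to one on $B_{1/2}$, and we set $\chi_r (x) = \chi (x / r)$.

\begin{lemma}
\label{lemma:inverse}
	If $\sup_B |A|$ is small enough, then for $q = \tfrac{3}{2}$ and $q = 2$ there are bounded operators $\cG^\pm : L^q (B) \rightarrow L^q_1 (B)$ with $D^\pm \cG^\pm = 1$.
\end{lemma}

\begin{proof}
	Convolution with $K$, placed on the right for $D_0^+$ and on the left for $D_0^-$, gives right inverses $\cG_0^\pm$ of $D_0^\pm$. By the Calder\'on--Zygmund inequality, they are bounded from $L^q (B)$ to $L^q_1 (B)$. The difference $Z^\pm = D^\pm - D_0^\pm$ is a bundle map of norm at most $C \sup_B |A|$. If this is small, then $\cG^\pm = \cG_0^\pm (1 + Z^\pm \cG_0^\pm)^{-1}$ is well-defined and has the stated properties.
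\end{proof}

\begin{lemma}
\label{lemma:parametrix}
	Let $A$ be normalized and $\xi \in \g$. There is a function $\varphi_0 \in L^2$, compactly supported in $B$, with $x_\mu \varphi_0 \in L^2_1$ for all $\mu$, such that $\psi_0 = \chi K \xi + \varphi_0$ satisfies
	\[
		D^+ \psi_0 = \xi \delta_0 + f, \qquad f \in \Ccpt (B; \cE).
	\]
	Furthermore, if $b_0$ is a smooth solution of $D^- b_0 = 0$ on $B$, then
	\begin{equation}
		\int \langle f, \overline{b}_0 \rangle = - \langle \xi, \overline{b}_0 (0) \rangle. \label{eq:mean_value}
	\end{equation}
\end{lemma}

\begin{proof}
	By Lemma~\ref{lemma:model}, $D^+ (K \xi) = \xi \delta_0 + h$, where $h$ is smooth away from the origin and $|h| \leqslant C |x|^{-2}$ on $B$. Thus $h \in L^{3/2} (B)$, and
	\[
		\psi_1 = \cG^+ h \in L^{3/2}_1 (B) \subset L^2 (B).
	\]
	By elliptic regularity, $\psi_1$ is smooth on $B - \{0\}$. Let $\varphi_0 = - \chi \psi_1$. Since $D^+ (K \xi - \psi_1) = \xi \delta_0$ on $B$, the remainder $f$ is smooth and supported in $\supp (\rd \chi)$.

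	Next, $|D^+ (x_\mu \varphi_0)| \leqslant C (|x| |h| + |\psi_1|)$, and the right-hand side is in $L^2 (B)$. As $x_\mu \varphi_0$ is in $L^2$ and has compact support, ellipticity gives $x_\mu \varphi_0 \in L^2_1$. Finally, \eqref{eq:mean_value} is \eqref{eq:adjoint} applied to the compactly supported distribution $\psi_0$ and to $b_0$.
\end{proof}

\bigskip

\section{Weakly stable connections on Euclidean four-space}
\label{sec:main}

We need two lemmas for the main theorem. In both, $A$ is a normalized, weakly stable Yang--Mills connection on $\R^4$. The first extends Theorem~\ref{theorem:gap} to spinors with a pole.

\begin{lemma}
\label{lemma:pole}
	There is a constant $C$, depending only on $A$, with the following property. Let $\xi \in \g$ and $\psi = \chi K \xi + \varphi$, where $\varphi \in L^2 (\R^4; \cE)$ has compact support and $x_\mu \varphi \in L^2_1$ for all $\mu$. Let $g = D^+ \psi$ on $\R^4 - \{0\}$, and assume that $|x| g \in L^2$. Then, for all $t \in \Ccpt (B - \{0\}; \cE)$,
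	\begin{equation}
		\left| \int |x|^2 \langle [F_j^+, \psi], t \rangle \right| \leqslant C \, \big\| |x| g \big\|_{L^2 (\R^4)} \, \| t \|_{L^2_1}. \label{ineq:pole}
	\end{equation}
\end{lemma}

\begin{proof}
	Let $a_\alpha = x e_\alpha \psi$. By Lemma~\ref{lemma:model}, $a_\alpha = (\rd \theta_\alpha) \xi + x e_\alpha \varphi$ on $B_{1/2} - \{0\}$. We remove the pole by an infinitesimal gauge transformation. For $0 < r < \tfrac{1}{2}$, define, on $\R^4 - \{0\}$,
	\[
		a_{\alpha, r} = a_\alpha - \rd_A (\chi_r \theta_\alpha \xi).
	\]
	Then $a_{\alpha, r} = a_\alpha$ outside of $B_r$. On $B_{1/2}$ we have $a_{\alpha, r} = \sigma \xi + w$, where
	\[
		\sigma = \rd \left( (1 - \chi_r) \theta_\alpha \right), \qquad w = x e_\alpha \varphi - \chi_r \theta_\alpha [A, \xi].
	\]
	The real 1-form $\sigma$ is smooth, because it vanishes near the origin. The term $\chi_r \theta_\alpha [A, \xi]$ is bounded and its derivative is $O (|x|^{-1})$, so it belongs to $L^2_1$. Hence $a_{\alpha, r}$ is a compactly supported element of $L^2_1 (\R^4)$.

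	We claim that the integral of $q^+ (a_{\alpha, r})$ over $B_r$ tends to zero with $r$. In the following estimates, which hold on $B_r$, the constant $C'$ may depend on $\xi$, but not on $r$. Since $\rd_A a_{\alpha, r} = \rd_A a_\alpha - \chi_r \theta_\alpha [F, \xi]$, Lemma~\ref{lemma:components} and \eqref{eq:twistor} give
	\[
		|\im D^+ a_{\alpha, r}| \leqslant |x| |g| + C' |x|^{-1}.
	\]
	Next, $|\sigma| \leqslant C' |x|^{-2}$ and $|w| \leqslant C' + |x| |\varphi|$. Moreover, $\langle \cA^+ (\sigma \xi), \sigma \xi \rangle = 0$, because $\langle [F_i^+, \xi], \xi \rangle = 0$. Therefore
	\[
		|\langle \cA^+ a_{\alpha, r}, a_{\alpha, r} \rangle| \leqslant C' \left( |\sigma| |w| + |w|^2 \right) \leqslant C' \left( |x|^{-2} + |x|^{-1} |\varphi| + |\varphi|^2 \right).
	\]
	So $|q^+ (a_{\alpha, r})|$ is bounded on $B_r$ by an integrable function that does not depend on $r$, and the claim follows.

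	Outside of $B_r$ we use \eqref{eq:trace_plus}. With Lemma~\ref{lemma:weitzenbock}, we get
	\[
		\lim_{r \rightarrow 0} \sum_\alpha Q (a_{\alpha, r}) = 3 \, \big\| |x| g \big\|_{L^2}^2.
	\]
	Each term of the sum is nonnegative. For small $r$, we have $a_{\alpha, r} = a_\alpha$ near the support of $t$, and there $|\im D^+ a_\alpha| \leqslant |x| |g|$. Apply \eqref{ineq:CS} to $a_{\alpha, r}$ and the test function $e_j x e_\alpha t$, and let $r \rightarrow 0$. This gives
	\[
		\left| \int \langle \cA^+ (x e_\alpha \psi), e_j x e_\alpha t \rangle \right| \leqslant C \, \big\| |x| g \big\|_{L^2} \, \| t \|_{L^2_1}.
	\]
	Summing over $\alpha$ and using \eqref{eq:recover_plus} proves \eqref{ineq:pole}.
\end{proof}

The second lemma extends the local fundamental solution to all of $\R^4$. The operator $D^+$ need not have closed range, so we only get an approximate solution. What matters is that its norm grows slowly as the error decreases.

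\begin{lemma}
\label{lemma:solvability}
	Let $\xi = [F_k^- (0), \eta]$ for some $k$ and some $\eta \in \g$, and let $f$ be as in Lemma~\ref{lemma:parametrix}. There is a constant $C$, such that for every $\epsilon \in (0, 1)$ there are functions $\psi_\epsilon \in L^2 (\R^4) \cap L^2_{1, \mathrm{loc}}$ and $g_\epsilon \in L^2 (\R^4)$, with $g_\epsilon = 0$ outside of $B$, that satisfy
	\[
		D^+ \psi_\epsilon = f - g_\epsilon, \qquad \| \psi_\epsilon \|_{L^2 (\R^4)} \leqslant C \epsilon^{-1/3}, \qquad \| g_\epsilon \|_{L^2} \leqslant \epsilon.
	\]
\end{lemma}

\begin{proof}
	Let $b \in \Ccpt (\R^4; \cE)$, and write
	\[
		M = \| D^- b \|_{L^2 (\R^4)}, \qquad N = \| b \|_{L^2 (B)}.
	\]
	The constants below do not depend on $b$ or $\epsilon$. On $B$, let $b_1 = \cG^- (D^- b|_B)$ and $b_0 = b - b_1$. Then $\| b_1 \|_{L^2_1 (B)} \leqslant C M$ and $D^- b_0 = 0$, so $b_0$ is smooth on $B$.

	Consider $v = \chi [F_k^-, b_0]$, extended by zero to $\R^4$. Inequality \eqref{ineq:gap} and the bound on $b_1$ control a negative Sobolev norm of $v$. Interior elliptic estimates for $b_0$ control a high one:
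	\[
		\| v \|_{L^2_{-1} (\R^4)} \leqslant C M, \qquad \| v \|_{L^2_{12} (\R^4)} \leqslant C \| b_0 \|_{L^2 (B)} \leqslant C (M + N).
	\]
	Since $\tfrac{3}{4} \cdot (-1) + \tfrac{1}{4} \cdot 12 = \tfrac{9}{4} > 2$, interpolation and the Sobolev embedding theorem give
	\[
		|v(0)| \leqslant C \| v \|_{L^2_{9/4}} \leqslant C M^{3/4} (M + N)^{1/4}.
	\]
	By \eqref{eq:mean_value} and the invariance of the inner product,
	\[
		\int \langle f, \overline{b}_0 \rangle = - \langle [F_k^- (0), \eta], \overline{b}_0 (0) \rangle = \langle \eta, \overline{v} (0) \rangle.
	\]
	Adding the contribution of $b_1$ and using Young's inequality, we obtain
	\begin{equation}
		\left| \int \langle f, \overline{b} \rangle \right| \leqslant C M + C M^{3/4} N^{1/4} \leqslant C \epsilon^{-1/3} M + \epsilon N. \label{ineq:dual}
	\end{equation}

	Thus $\int \langle f, \overline{b} \rangle$ is a linear function of the pair $(D^- b, b|_B) \in L^2 (\R^4) \oplus L^2 (B)$. It has norm at most one when this direct sum is normed by the right-hand side of \eqref{ineq:dual}. By the Hahn--Banach and Riesz theorems, there are $\psi_\epsilon \in L^2 (\R^4)$ and $g_\epsilon \in L^2 (B)$, with the stated bounds, such that
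	\[
		\int \langle f, \overline{b} \rangle = - \int \langle \psi_\epsilon, \overline{D^- b} \rangle + \int_B \langle g_\epsilon, \overline{b} \rangle
	\]
	for all $b$. By \eqref{eq:adjoint}, this says that $D^+ \psi_\epsilon = f - g_\epsilon$ weakly. Elliptic regularity gives $\psi_\epsilon \in L^2_{1, \mathrm{loc}}$.
\end{proof}

\smallskip

Our main theorem is the following.

\begin{theorem}
\label{theorem:main}
	Let $G$ be a compact, connected Lie group, and let $A$ be a smooth Yang--Mills connection on a principal $G$-bundle over $\R^4$, of finite or infinite action. Then the following are equivalent:
	\begin{enumerate}
		\item $A$ is weakly stable.
		\item $\ad (F_j^+) \circ \ad (F_k^-) = 0$ at every point, for all $j$ and $k$.
		\item For every simple ideal $\s \subseteq \g$, either $F_\s^+ \equiv 0$ or $F_\s^- \equiv 0$.
	\end{enumerate}
	In particular, if $\g$ is simple, then $A$ is weakly stable if and only if it is self-dual or anti-self-dual.
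\end{theorem}

\begin{proof}
	Assume (1). Statement (2) is invariant under translations, dilations, and gauge transformations. So it is enough to prove it at the origin, for a normalized connection. Fix $j$, $k$, and $\eta \in \g$, and let
	\[
		\xi = [F_k^- (0), \eta], \qquad \zeta = [F_j^+ (0), \xi].
	\]
	We have to show that $\zeta = 0$. The constants below may depend on $A$ and $\eta$, but not on the parameters $\epsilon$, $R$, and $s$.

	Take $\psi_0$ from Lemma~\ref{lemma:parametrix}, and $\psi_\epsilon$ and $g_\epsilon$ from Lemma~\ref{lemma:solvability}. For $R > 2$, let
	\[
		\psi = \psi_0 - \chi_R \psi_\epsilon = \chi K \xi + \varphi, \qquad \varphi = \varphi_0 - \chi_R \psi_\epsilon.
	\]
	Then $\varphi$ is as in Lemma~\ref{lemma:pole}, and $\| \varphi \|_{L^2} \leqslant C \epsilon^{-1/3}$. Since $\chi_R = 1$ on $B$, away from the origin we have
	\[
		g = D^+ \psi = g_\epsilon - \sum_\nu (\partial_\nu \chi_R) \, \psi_\epsilon \, \overline{e}_\nu.
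	\]
	The function $|x| |\rd \chi_R|$ is bounded independently of $R$, and it vanishes on $B_{R/2}$. Hence
	\[
		\big\| |x| g \big\|_{L^2} \leqslant \epsilon + C \| \psi_\epsilon \|_{L^2 (\R^4 - B_{R/2})}.
	\]
	As $\psi_\epsilon$ is square integrable, we can choose $R$, depending on $\epsilon$, so that the right-hand side is at most $2 \epsilon$. Lemma~\ref{lemma:pole} now gives
	\begin{equation}
		\left| \int |x|^2 \langle [F_j^+, \chi K \xi + \varphi], t \rangle \right| \leqslant C \epsilon \| t \|_{L^2_1}, \qquad t \in \Ccpt (B - \{0\}; \cE). \label{ineq:key}
	\end{equation}

	Fix a nonnegative function $\tau \in \Ccpt ((0,1))$ with $\int_0^1 \tau (\rho) \rho^2 \, \rd \rho = 1$. For $0 < s < \tfrac{1}{2}$, we use the test function
	\[
		t_s (x) = \tau \left( \frac{|x|}{s} \right) \frac{x}{|x|} \, \zeta.
	\]
	It is bounded independently of $s$, it is supported in $B_s - \{0\}$, and $\| t_s \|_{L^2_1} \leqslant C s$. The unit 3-sphere has volume $2 \pi^2$, so the pole contributes
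	\[
		\int |x|^2 \langle [F_j^+, K \xi], t_s \rangle = \int \frac{\tau (|x| / s)}{2 \pi^2 |x|} \, \langle [F_j^+ (x), \xi], \zeta \rangle = s^3 |\zeta|^2 + O (s^4).
	\]
	By the Cauchy--Schwarz inequality, the rest of $\psi$ contributes
	\[
		\left| \int |x|^2 \langle [F_j^+, \varphi], t_s \rangle \right| \leqslant C s^2 \| \varphi \|_{L^2} \| t_s \|_{L^2} \leqslant C s^4 \epsilon^{-1/3}.
	\]
	Substituting these into \eqref{ineq:key} and dividing by $s^3$, we get
	\[
		|\zeta|^2 \leqslant C \left( s + s \epsilon^{-1/3} + \epsilon s^{-2} \right).
	\]
	With $\epsilon = s^{5/2}$, the right-hand side is $C (s + s^{1/6} + s^{1/2})$. Letting $s \rightarrow 0$ gives $\zeta = 0$, which proves (2).

	Next, assume (2), and let $\s$ be a simple ideal. By Lemma~\ref{lemma:lie}, at every point and for every pair $(j,k)$, the $\s$-component of $F_j^+$ or of $F_k^-$ vanishes. Hence at every point $F_\s^+ = 0$ or $F_\s^- = 0$. If $F_\s^+$ is not identically zero, then $F_\s^-$ vanishes on a nonempty, open set. The Yang--Mills equation and the Bianchi identity give $\rd_A F_\s^- = 0$ and $\rd_A^* F_\s^- = 0$. So, by the Weitzenb\"ock formula, $|\nabla^* \nabla F_\s^-| \leqslant C |F| |F_\s^-|$. Aronszajn's theorem \cite{A57} states that a solution of such an inequality on a connected manifold is identically zero if it vanishes on a nonempty, open set. This proves (3).

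	Finally, assume (3). The form $Q$ is the sum of its restrictions to the center and to the simple ideals. On the center, it equals $\| \rd a \|_{L^2}^2$. On an ideal with $F_\s^\pm \equiv 0$, it equals $\| \im D^\pm a \|_{L^2}^2$, by Lemma~\ref{lemma:weitzenbock}. This proves (1).
\end{proof}

\begin{remark}
	The central component of $F$ can be any closed and coclosed 2-form, and different simple ideals can have different dualities. The proof uses the twistor spinor $x$ on all of $\R^4$. Thus, it does not classify stable connections on other homogeneous four-manifolds, such as tori. It also gives no lower bound on the Morse index beyond its positivity.
\end{remark}

\bigskip

\section{Applications}
\label{sec:applications}

\subsection{The four-sphere}

We begin with the problem from the Introduction.

\begin{theorem}
\label{theorem:sphere}
	Let $G$ be a compact, connected Lie group, and let $A$ be a smooth Yang--Mills connection on a principal $G$-bundle, $P$, over the round $S^4$. Then $A$ is weakly stable if and only if it minimizes the action among all connections on $P$. In this case, $F_\s$ is self-dual or anti-self-dual for every simple ideal $\s$, and the central component of $F$ vanishes.

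	In particular, if $\g$ is simple, then every weakly stable Yang--Mills connection on $S^4$ is self-dual or anti-self-dual.
\end{theorem}

\begin{proof}
	Minimizers are weakly stable. Conversely, let $A$ be weakly stable. In dimension four, the Yang--Mills equation and the form \eqref{eq:Q} are conformally invariant. Thus, stereographic projection turns $A$ into a weakly stable Yang--Mills connection on $\R^4$. By Theorem~\ref{theorem:main} and continuity, each $F_\s$ is self-dual or anti-self-dual on $S^4$. The central component of $F$ is a harmonic 2-form on $S^4$, and hence it is zero.

	If $F'$ is the curvature of any connection on $P$, then
	\[
		\int |F'|^2 \geqslant \sum_\s \left| \int \left( |(F'_\s)^+|^2 - |(F'_\s)^-|^2 \right) \right|.
	\]
	By Chern--Weil theory, the right-hand side depends only on $P$. Equality holds for $A$, so $A$ is a minimizer.
\end{proof}

\begin{example}
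	Let $A_1$ and $A_2$ be nonflat connections on $S^4$ with structure groups $\SU(n_1)$ and $\SU(n_2)$, the first self-dual and the second anti-self-dual. Their direct sum is a minimizer for the group $\SU(n_1) \times \SU(n_2)$. By Theorem~\ref{theorem:sphere}, it is unstable for the group $\SU(n_1 + n_2)$, whatever the charges, positions, and sizes of the two summands are.
\end{example}

\subsection{Three dimensions}

Dimensional reduction gives a vanishing theorem, again with no condition at infinity.

\begin{corollary}
\label{corollary:three}
	If $\g$ is semisimple, then every weakly stable Yang--Mills connection on $\R^3$ is flat.
\end{corollary}

\begin{proof}
	The pullback of such a connection to $\R^4 = \R \times \R^3$ is a Yang--Mills connection, and its curvature has no $\rd x_0$ component. Write a variation as $a + \phi \, \rd x_0$, where $a$ has no $\rd x_0$ component either. If $Q_3$ and $\rd_A$ denote the Hessian and the covariant derivative on $\R^3$, then
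	\[
		Q (a + \phi \, \rd x_0) = \int_\R Q_3 \left( a (x_0, \cdot) \right) \rd x_0 + \| \partial_0 a - \rd_A \phi \|_{L^2 (\R^4)}^2 \geqslant 0.
	\]
	So the pullback is weakly stable. It also satisfies $|F_\s^+| = |F_\s^-|$ for every $\s$. By Theorem~\ref{theorem:main}, $F_\s = 0$.
\end{proof}

\subsection{Curvature on closed manifolds}

Blow-up limits of connections with unbounded action need not have finite action. Since Theorem~\ref{theorem:main} allows this, it applies to stable connections on any closed manifold of dimension three or four, uniformly in the bundle.

\begin{theorem}
	Let $X$ be a closed Riemannian manifold, and let $(A_n)$ be a sequence of weakly stable Yang--Mills connections on principal $G$-bundles $P_n \rightarrow X$. Let $M_n$ be the maximum of $|F_{A_n}|$, and assume that it is attained at $x_n$.
	\begin{enumerate}
		\item If $X$ has dimension three and $\g$ is semisimple, then $(M_n)$ is bounded.
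		\item If $X$ is oriented and has dimension four, $\g$ is simple, and $M_n \rightarrow \infty$, then
		\[
			\lim_{n \rightarrow \infty} \frac{\min \left\{ |F_{A_n}^+ (x_n)|, |F_{A_n}^- (x_n)| \right\}}{M_n} = 0.
		\]
	\end{enumerate}
\end{theorem}

\begin{proof}
	Consider any subsequence along which $M_n \rightarrow \infty$, and multiply the metric by $M_n$. In normal coordinates at $x_n$, the rescaled metrics converge smoothly on compact sets to the Euclidean metric. The rescaled curvatures have norm at most one, with equality at the origin.

	By Uhlenbeck's theorem \cite{U82} and elliptic regularity, Yang--Mills connections with uniformly bounded curvature have a subsequence that converges smoothly on compact sets, after gauge transformations; cf. \cite[Section~4.4]{DK90}. The limit is a Yang--Mills connection on Euclidean space with $|F(0)| = 1$. It is weakly stable, because for a fixed, compactly supported $a$, the integral \eqref{eq:Q} converges along the subsequence.

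	In case (1), this contradicts Corollary~\ref{corollary:three}. In case (2), Theorem~\ref{theorem:main} gives $F^+ (0) = 0$ or $F^- (0) = 0$. Thus every subsequence has a further subsequence along which the quotient tends to zero, which proves the claim.
\end{proof}

\bigskip

\appendix

\section{Quaternions and compact Lie algebras}
\label{app:algebra}

\subsection{Quaternionic identities}

The adjoint of left (or right) multiplication by $c \in \HH$ is left (or right) multiplication by $\overline{c}$. Checking on the basis elements shows that
\begin{equation}
	\sum_\alpha \overline{e}_\alpha c \, e_\alpha = \sum_\alpha e_\alpha c \, \overline{e}_\alpha = 4 \re (c). \label{eq:quaternion_sum}
\end{equation}
By linearity, this also holds for $c \in \cE$. Multiplying $x \overline{c} + c \overline{x} = 2 \langle x, c \rangle$ by $x$ from the right gives
\begin{equation}
	x \overline{c} x = 2 \langle x, c \rangle x - |x|^2 c. \label{eq:reflection}
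\end{equation}
The inner product of 2-forms is $\langle \Omega, \Xi \rangle = \sum_{\mu < \nu} \langle \Omega_{\mu \nu}, \Xi_{\mu \nu} \rangle$, so that $2 \langle \Omega^\pm, \Xi \rangle = \sum_i \langle \Omega_i^\pm, \Xi_i^\pm \rangle$.

\begin{lemma}
\label{lemma:components}
	For every $\g$-valued 1-form $a$ on $\R^4$,
	\[
		|\im D^\pm a|^2 = 2 |(\rd_A a)^\pm|^2, \qquad \langle \cA^\pm a, a \rangle = 2 \langle F^\pm, [a \wedge a] \rangle.
	\]
\end{lemma}

\begin{proof}
	The $e_1$-component of $D^\pm a$ is
	\[
		\nabla_0 a_1 - \nabla_1 a_0 \pm (\nabla_2 a_3 - \nabla_3 a_2) = (\rd_A a)_1^\pm.
	\]
	The other two imaginary components follow by cyclic permutation. This proves the first identity. Next,
	\[
		e_1 a = - a_1 + e_1 a_0 - e_2 a_3 + e_3 a_2, \qquad a e_1 = - a_1 + e_1 a_0 + e_2 a_3 - e_3 a_2.
	\]
	Hence the first summand of $\cA^\pm$ contributes
	\[
		2 \langle F_1^\pm, [a_0, a_1] \pm [a_2, a_3] \rangle = \langle F_1^\pm, [a \wedge a]_1^\pm \rangle
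	\]
	to $\langle \cA^\pm a, a \rangle$. Summing over the cyclic permutations proves the second identity.
\end{proof}

\subsection{Products in simple Lie algebras}

A simple Lie algebra has many commuting pairs of elements, but the following standard fact shows that their adjoint actions cannot have zero product.

\begin{lemma}
\label{lemma:lie}
	Let $\s$ be a compact, simple Lie algebra, and let $X, Y \in \s$. If $\ad (Y) \circ \ad (X) = 0$, then $X = 0$ or $Y = 0$.
\end{lemma}

\begin{proof}
	Let $\mathfrak{a}$ be the image of $\ad (X)$, and let $\mathfrak{c}$ be its kernel. Since $\ad (X)$ is skew-symmetric, $\s = \mathfrak{c} \oplus \mathfrak{a}$. The Jacobi identity gives $[\mathfrak{c}, \mathfrak{a}] \subseteq \mathfrak{a}$. Thus, the subalgebra $\mathfrak{h}$ generated by $\mathfrak{a}$ is normalized by both $\mathfrak{c}$ and $\mathfrak{a}$, and so it is an ideal. By hypothesis, $Y$ commutes with $\mathfrak{a}$, and hence with $\mathfrak{h}$. If $X \neq 0$, then $\mathfrak{h} \neq 0$, so $\mathfrak{h} = \s$. Then $Y$ is central, which means that $Y = 0$.
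\end{proof}

\begin{thebibliography}{99}

\bibitem{A57} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) \textbf{36} (1957), 235--249.

\bibitem{B26} M.~Badran, \emph{Stable solutions in the abelian Higgs model}, arXiv:2609.11647 (2026).

\bibitem{BL81} J.-P.~Bourguignon and H.~B.~Lawson, Jr., \emph{Stability and isolation phenomena for Yang--Mills fields}, Comm. Math. Phys. \textbf{79} (1981), 189--230.

\bibitem{BLS79} J.-P.~Bourguignon, H.~B.~Lawson, Jr., and J.~Simons, \emph{Stability and gap phenomena for Yang--Mills fields}, Proc. Nat. Acad. Sci. U.S.A. \textbf{76} (1979), 1550--1553.

\bibitem{BCL77} L.~S.~Brown, R.~D.~Carlitz, and C.~Lee, \emph{Massless excitations in pseudoparticle fields}, Phys. Rev. D \textbf{16} (1977), 417--422.

\bibitem{DK90} S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

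\bibitem{H65} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\overline{\partial}$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{JR81} R.~Jackiw and P.~Rossi, \emph{Zero modes of the vortex-fermion system}, Nuclear Phys. B \textbf{190} (1981), 681--691.

\bibitem{M15} M.~Maridakis, \emph{Spinor pairs and the concentration principle for Dirac operators}, arXiv:1510.07004 (2015).

\bibitem{M84} M.~J.~Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. \textbf{19} (1984), 57--84.

\bibitem{N21} \'A.~Nagy, \emph{Conjugate linear perturbations of Dirac operators and Majorana fermions}, arXiv preprint (2021).

\bibitem{SSU89} L.~M.~Sibner, R.~J.~Sibner, and K.~Uhlenbeck, \emph{Solutions to Yang--Mills equations that are not self-dual}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989), 8610--8613.

\bibitem{S10} M.~Stern, \emph{Geometry of minimal energy Yang--Mills connections}, J. Differential Geom. \textbf{86} (2010), 163--188.

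\bibitem{T83} C.~H.~Taubes, \emph{Stability in Yang--Mills theories}, Comm. Math. Phys. \textbf{91} (1983), 235--263.

\bibitem{U82} K.~K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\end{thebibliography}

\end{document}
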